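\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newcommand*{\CC}{\mathbb{C}}
\newcommand*{\KH}{\mathbb{K}}
\newcommand*{\LH}{\mathbb{L}}
\newcommand*{\E}{\mathcal{E}}
\newcommand*{\F}{\mathcal{F}}
\newcommand*{\OO}{\mathcal{O}}
\newcommand*{\PP}{\mathcal{P}}
\newcommand*{\T}{\mathcal{T}}
\newcommand*{\CI}{\langle\mathcal{CI}\rangle}
\newcommand*{\Dirac}{\mathsf{D}}
\newcommand*{\red}{\mathsf{r}}
\newcommand*{\cop}{\mathsf{cop}}
\newcommand*{\thick}{\mathsf{thick}}
\newcommand*{\weights}{\mathbf{P}}
\renewcommand*{\top}{\mathsf{top}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\id}{id}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
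\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Complex quantum groups and assembly with coefficients]{Complex quantum groups and the Baum-Connes assembly map with coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a dual Dirac morphism for every complex semisimple quantum group $G_q$. Consequently the Baum-Connes assembly map of $G_q$ is split injective for all coefficient algebras. We identify a complement to its image, and show that the map becomes bijective once the coefficients are tensored with the quantum flag manifold. This extends the work of Monk and Voigt, and of Voigt, on trivial coefficients.

The proof rests on a duality for a circle bundle over the quantum flag manifold, implemented by left and right creation operators on a Fock space. The same duality gives equivariant Poincar\'e duality for all full quantum flag manifolds, and the Baum-Connes conjecture with arbitrary coefficients for the dual of the $q$-deformation of any simply connected compact semisimple Lie group.
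\end{abstract}

\maketitle

\section{Introduction}

For a second countable locally compact group $G$ acting on a separable $C^*$-algebra $A$, the Baum-Connes conjecture with coefficients \cite{BCH} predicts the bijectivity of the assembly map
$$
\mu_A: K^{\top}_*(G;A) \rightarrow K_*(G \ltimes_\red A).
$$
If $G$ is a connected Lie group then $\mu_\CC$ is bijective \cite{CEN}, and Kasparov's dual Dirac element shows that $\mu_A$ is split injective for every $A$ \cite{Kasparov}. For simple groups of higher rank, surjectivity with general coefficients is an open problem.

Now let $G$ be a simply connected complex semisimple group with maximal compact subgroup $K$, and let $G_q$ be the Drinfeld double of the $q$-deformation $K_q$. By letting $q$ tend to $1$, Monk and Voigt \cite{MV} obtained a quantum assembly map $K_*(K \ltimes C(K)) \rightarrow K_*(C^*_\red(G_q))$ and proved that it is bijective. A counterpart for a real quantum group is given in \cite{GE}. Voigt \cite{Vassembly} then defined assembly maps
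$$
\mu_A: K^{\top}_*(G_q;A) \rightarrow K_*(G_q \ltimes_\red A)
$$
for all $G_q$-$C^*$-algebras in the framework of Meyer and Nest \cite{MN}. He showed that $\mu_\CC$ is compatible with the map of \cite{MV} and is therefore bijective. These arguments use the explicit structure of $C^*_\red(G_q)$, and they do not apply to general coefficients.

Our main result, Theorem \ref{main}, concerns arbitrary $G$ and arbitrary $A$. It states that $\mu_A$ is naturally split injective, and that
$$
K_*(G_q \ltimes_\red A) = \im(\mu_A) \oplus \ker\bigl(K_*(G_q \ltimes_\red A) \rightarrow K_*(G_q \ltimes_\red (A \boxtimes C(K_q/T)))\bigr),
$$
where $K_q/T$ is the full quantum flag manifold and $\boxtimes$ is the braided tensor product. Moreover, the assembly map with coefficients in $A \boxtimes C(K_q/T)$ is always bijective. For $A = \CC$ the above kernel is easily seen to vanish, which gives back the known theorem. For products of copies of $SL(2,\CC)$ it vanishes for all $A$.

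The central step is to show that $C(K_q/T)$ is built from finitely many copies of $C_0(G_q/K_q)$ in the category $KK^{G_q}$. This has further consequences. Equivariant Poincar\'e duality for $K_q/T$ was proved for $SU(2)$ in \cite{NV} and for $SU(3)$ in \cite{VYflag}; we obtain it for all $K$ in Theorem \ref{poincare}. The Baum-Connes conjecture for the discrete dual $\hat{K}_q$ was proved in its strong form for $q = 1$ in \cite{MNcompact} and for $SU_q(2)$ in \cite{Vfree}, and with trivial coefficients for $SU_q(3)$ in \cite{VYflag}. In Theorem \ref{discrete} we show that the assembly map of $\hat{K}_q$ is bijective for all $K$ and all coefficients.

The papers \cite{NV}, \cite{Vfree}, \cite{VYflag} start from a Dirac or Bernstein-Gelfand-Gelfand operator on $K_q/T$. We work instead with creation operators on the Fock space $\bigoplus_n V(n\rho)$. The underlying Cartan subproduct systems, and their relation to quantum homogeneous spaces, are studied in \cite{BGN}; we prove directly what we need about them. Producing a duality class from left and right creation operators is an idea of Kaminker and Putnam \cite{KP}, which Arici, Gerontogiannis and Neshveyev \cite{AGN} carried out for Temperley-Lieb subproduct systems, corresponding to rank one. The way we extract a splitting from this class is modelled on the co-assembly maps of Emerson and Meyer \cite{EM}. To pass from compact to complex quantum groups we apply our duality to $K \times K$, and use the relation between actions of $K_q \times K_q$ and of $G_q$ due to Kitamura \cite{Kitamura}.

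We do not prove that $\mu_A$ is surjective for all $A$ when $G$ has a simple factor of higher rank. Property (T) \cite{Arano} presents the same obstacle here as for classical groups.

The paper proceeds as follows. Section \ref{secprelim} fixes conventions and lists the results we rely on. Section \ref{secfock} contains the analysis on the Fock space, and in section \ref{secduality} we turn it into a duality in equivariant $KK$-theory. In section \ref{secflag} we apply this to the flag manifold with its action of $G_q$. The assembly maps are treated in section \ref{secassembly}.

As for notation, $\KH(\E)$ and $\LH(\E)$ are the compact and the adjointable operators on a Hilbert module $\E$, and $\equiv$ means equality modulo compact operators. Square brackets around a set denote its closed linear span. Tensor products of $C^*$-algebras are minimal, inner products are linear in the second variable, and all $C^*$-algebras entering $KK$-theory are separable. Kasparov products are written as compositions of morphisms.

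\section{Preliminaries} \label{secprelim}

This section sets out what we need about $q$-deformations and equivariant Kasparov theory.

\subsection{Quantum groups}

Our references are \cite{NT} and \cite{VYbook}. Fix $q \in (0,1)$, a simply connected complex semisimple group $G$, a maximal compact subgroup $K$ and a maximal torus $T \subset K$. Let $W$ be the Weyl group, $w_0$ its longest element, $\weights^+ \subset \weights$ the dominant weights in the weight lattice, and $\rho$ the sum of the fundamental weights. We write $\Delta, \epsilon, S, \phi$ for the coproduct, counit, antipode and Haar state of $C(K_q)$, and use Sweedler notation for polynomial functions.

By a representation of $K_q$ we mean a Hilbert space $V$ with a left coaction $\eta \mapsto v(1 \otimes \eta)$, where $v \in M(C(K_q) \otimes \KH(V))$ is unitary. Its coefficients are $v(\xi,\eta) = (\id \otimes \langle \xi, \,\cdot\; \eta \rangle)(v)$, and we put $v_{ij} = v(e_i,e_j)$ for an orthonormal basis of vectors $e_i$ of weights $\varepsilon_i$. Thus
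\begin{equation} \label{coeff}
v(\xi,\eta)\, v(\xi',\eta') = v(\xi \otimes \xi', \eta \otimes \eta'), \qquad \Delta(v_{ij}) = \sum_k v_{kj} \otimes v_{ik}.
\end{equation}
Let $V(\lambda)$ be the irreducible representation of highest weight $\lambda$ and $d_\lambda$ its quantum dimension. Weight multiplicities and fusion rules are the classical ones. After composing the embedding $T \subset K_q$ with the inversion of $T$ if necessary, the orthogonality relations for $V(\lambda)$ read
$$
\phi(v_{ij}^* v_{kl}) = \delta_{ik}\delta_{jl}\, q^{-(2\rho,\varepsilon_i)}/d_\lambda, \qquad \phi(v_{ij} v_{kl}^*) = \delta_{ik}\delta_{jl}\, q^{(2\rho,\varepsilon_j)}/d_\lambda.
$$
Hence, if $x_\lambda$ and $y_\lambda$ are unit vectors of highest and lowest weight, then
\begin{equation} \label{schur}
\phi(v(x_\lambda,\xi)^* v(x_\lambda,\eta)) = c_\lambda \langle \xi,\eta \rangle = \phi(v(\xi,y_\lambda) v(\eta,y_\lambda)^*),
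\end{equation}
where, by the Weyl dimension formula,
\begin{equation} \label{clambda}
c_\lambda = \frac{q^{-(2\rho,\lambda)}}{d_\lambda} = \prod_{\alpha > 0} \frac{1 - q^{2(\rho,\alpha)}}{1 - q^{2(\lambda + \rho,\alpha)}}.
\end{equation}
In particular, $c_{\mu + n\rho}$ converges for $n \rightarrow \infty$ to a positive limit independent of $\mu$.

There is a $*$-automorphism $\tau$ of $C(K_q)$ which reverses the coproduct and induces the identity on $T$. In bases in which the generators of $U_q(\mathfrak{g})$ act by real matrices it is given by $\tau(v_{ij}) = q^{(\rho,\varepsilon_j - \varepsilon_i)} v_{ji}$. Using $\tau$ one can convert right coactions of $C(K_q)$ into left coactions.

An action of $G_q = K_q \bowtie \hat{K}_q$ on a $C^*$-algebra $A$ is a Yetter-Drinfeld structure \cite{NV}. It consists of a left coaction $a \mapsto a_{(-1)} \otimes a_{(0)}$ of $C(K_q)$ and an action of $\hat{K}_q$, written as a module structure over the polynomial functions on $K_q$, such that the coaction sends $f \cdot a$ to $f_{(1)} a_{(-1)} S(f_{(3)}) \otimes f_{(2)} \cdot a_{(0)}$. Two examples will be used throughout:
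$$
X = C(K_q/T), \qquad E = C_0(G_q/K_q) = \ind_{K_q}^{G_q}(\CC).
$$
The algebra $X$ inherits from $C(K_q)$ the coaction $\Delta$ and the adjoint action $f \cdot a = f_{(1)} a S(f_{(2)})$. The algebra $E$ is $C^*(K_q) = \bigoplus_\lambda \KH(V(\lambda))$, on which $K_q$ acts by conjugation and $\hat{K}_q$ by translation.

\subsection{Representation rings}

We identify the representation ring of $K_q$ with $R(K) = R(T)^W$. By \cite{Steinberg}, $R(T)$ is a free $R(K)$-module with a basis of characters $(e^{\mu_w})_{w \in W}$ such that $\mu_1 = 0$. Weyl's formula
$$
\chi(a) = \frac{\sum_w \operatorname{sgn}(w)\, w(a e^\rho)}{\sum_w \operatorname{sgn}(w)\, e^{w\rho}}
$$
defines an $R(K)$-linear map $\chi: R(T) \rightarrow R(K)$ with $\chi(e^\lambda) = [V(\lambda)]$ for $\lambda \in \weights^+$. The pairing $\chi(ab)$ is perfect \cite[Proposition 1.6]{KL}. In other words,
\begin{equation} \label{perfect}
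R(T) \rightarrow \Hom_{R(K)}(R(T),R(K)), \qquad b \mapsto \chi(b\,\cdot\,)
\end{equation}
is an isomorphism of $R(T)$-modules.

\subsection{Equivariant Kasparov theory} \label{seckk}

The following facts can be found in sections 3 and 4 of \cite{NV}. The equivariant Kasparov category of a regular locally compact quantum group is triangulated by the mapping cone triangles. Every homotopy invariant, stable and split exact functor from equivariant $C^*$-algebras to an additive category factors uniquely through it. We write $\thick(B)$ for the smallest triangulated subcategory which contains $B$ and is closed under retracts.

For a closed subgroup $H \subset T$, induction from $H$ to $K_q$ is a triangulated functor which is right adjoint to restriction. In particular,
\begin{equation} \label{frobenius}
KK^{K_q}_*(Y, C(K_q/H)) \rightarrow KK^H_*(Y,\CC), \qquad z \mapsto \epsilon \circ \res(z)
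\end{equation}
is bijective, so that $K_0^{K_q}(C(K_q/H)) = R(H)$ and $K_1^{K_q}(C(K_q/H)) = 0$. If $\xi$ is a unit vector of weight $\nu$ in a finite dimensional representation $V$, then
\begin{equation} \label{linebundle}
f_\xi = \sum_{i,j} e_{ij} \otimes v(\xi,e_i)^* v(\xi,e_j)
\end{equation}
is an invariant projection on $V \otimes C(K_q/H)$. Its class is $e^\nu|_H$, because $\id \otimes \epsilon$ maps it to the projection onto $\CC\xi$.

For a $G_q$-$C^*$-algebra $A$, the braided tensor product $A \boxtimes -$ defines triangulated functors on $KK^{K_q}$ and on $KK^{G_q}$, compatible with restriction. It makes $KK^{G_q}$ a monoidal category with unit $\CC$.

Let $\CI \subset KK^{G_q}$ be the localising subcategory generated by the algebras induced from $K_q$. By \cite{Vassembly} it is complementary to the kernel of the restriction functor to $KK^{K_q}$. Thus every $A$ admits a morphism $\tilde{A} \rightarrow A$, unique up to isomorphism, which has $\tilde{A} \in \CI$ and is invertible in $KK^{K_q}$. The assembly map is the induced map
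$$
\mu_A: K_*^\top(G_q;A) = K_*(G_q \ltimes_\red \tilde{A}) \rightarrow K_*(G_q \ltimes_\red A).
$$
Complementarity also implies that a morphism between objects of $\CI$ is invertible as soon as it is invertible in $KK^{K_q}$. For $A = \CC$ we denote the morphism $\tilde{A} \rightarrow A$ by $\Dirac: \PP \rightarrow \CC$. A \emph{dual Dirac morphism} is a left inverse of $\Dirac$.

\section{Toeplitz operators on the Fock space} \label{secfock}

In this section we represent two quantum homogeneous spaces on one Hilbert space, in such a way that they commute modulo compact operators.

\subsection{Cartan projections}

For dominant weights $\lambda_1, \dots, \lambda_k$ let $p_{\lambda_1,\dots,\lambda_k}$ be the projection of $V(\lambda_1) \otimes \cdots \otimes V(\lambda_k)$ onto its unique copy of $V(\lambda_1 + \cdots + \lambda_k)$. In rank one, estimates of the following kind go back to \cite{VV}.

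\begin{lemma} \label{cartan}
For all $\mu,\nu \in \weights^+$ we have
$$
\lim_{n \rightarrow \infty} \| (p_{\nu,n\rho} \otimes 1)(1 \otimes p_{n\rho,\mu}) - p_{\nu,n\rho,\mu} \| = 0.
$$
\end{lemma}

\begin{proof}
Put $\lambda = n\rho$, $e = p_{\nu,\lambda} \otimes 1$, $f = 1 \otimes p_{\lambda,\mu}$ and $g = p_{\nu,\lambda,\mu}$. Since $g \leq e$ and $g \leq f$, we have $(ef - g)(ef - g)^* = efe - g$. Let $\Tr_q$ be the quantum trace on intertwiners, which takes the value $d_\sigma$ on a minimal projection of type $V(\sigma)$. The partial quantum trace of $p_{\nu,\lambda}$ over $V(\nu)$ is an intertwiner of $V(\lambda)$, and hence equals the scalar $d_{\nu + \lambda}/d_\lambda$. Therefore
$$
\Tr_q(efe - g) = d_{\nu + \lambda} d_{\lambda + \mu}/d_\lambda - d_{\nu + \lambda + \mu}.
$$
If $V(\sigma)$ occurs in $V(\nu) \otimes V(\lambda) \otimes V(\mu)$, Frobenius reciprocity gives $d_\lambda \leq d_\nu d_\sigma d_\mu$, and so $d_{\nu + \lambda + \mu} \leq d_\nu^2 d_\mu^2 d_\sigma$. As $efe - g$ is positive, we conclude that
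$$
\|ef - g\|^2 \leq \frac{\Tr_q(efe - g)}{\min_\sigma d_\sigma} \leq d_\nu^2 d_\mu^2 \Bigl(\frac{c_\lambda\, c_{\nu + \lambda + \mu}}{c_{\nu + \lambda}\, c_{\lambda + \mu}} - 1\Bigr).
$$
This tends to zero by \eqref{clambda}.
\end{proof}

\subsection{Left and right Toeplitz operators}

From now on let $H \subset T$ be the kernel of the character $e^\rho$, and put
$$
\OO = C(K_q/H), \qquad \OO' = C(H \backslash K_q).
$$
By \eqref{coeff}, $\OO$ is the closed span of the $v(\xi,\eta)$ for which $\xi$ has weight in $\mathbb{Z}\rho$, and $\OO'$ is the closed span of those for which $\eta$ has weight in $\mathbb{Z}\rho$.

We realise $V_n = V(n\rho)$ inside $V(\rho)^{\otimes n}$, with extremal vectors $x_n = x_\rho^{\otimes n}$ and $y_n = y_\rho^{\otimes n}$, and abbreviate $c_n = c_{n\rho}$. For $\xi \in V_1$ set
$$
a_\xi = v(x_1,\xi) \in \OO, \qquad b_\xi = v(\xi,y_1)^* \in \OO'.
$$
The next statement is well known, and we recall the argument.

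\begin{lemma} \label{generators}
The elements $a_\xi$ generate the $C^*$-algebra $\OO$, and the elements $b_\xi$ generate $\OO'$.
\end{lemma}

\begin{proof}
The $*$-algebra generated by the $a_\xi$ contains all $v(x_m,\xi)^* v(x_n,\eta)$. These span the coefficients $v(\bar{x}_m \otimes x_n, \,\cdot\,)$ of $\bar{V}_m \otimes V_n$, where $\bar{x}_m$ is a lowest weight vector of the conjugate representation. So the algebra contains $v(t(\bar{x}_m \otimes x_n),\eta)$ for every intertwiner $t: \bar{V}_m \otimes V_n \rightarrow V$ and every $\eta \in V$.

The tensor product of a lowest and a highest weight vector is cyclic. Hence $t \mapsto t(\bar{x}_m \otimes x_n)$ is an injective map into the weight space of $V$ of weight $(n - m)\rho$. If $V$ and $n - m$ are fixed and $m$ is large, the dimension of this weight space is the multiplicity of $V_n$ in $V_m \otimes V$, so the map is onto. This proves the first claim. The second follows in the same way from the cyclic vectors $\bar{y}_m \otimes y_n$, using $w_0\rho = -\rho$.
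\end{proof}

Let $\F = \bigoplus_{n \geq 0} V_n$. By \eqref{schur} there are isometries $I, J: \F \rightarrow L^2(K_q)$ with
$$
I\zeta = c_n^{-1/2}\, v(x_n,\zeta), \qquad J\zeta = c_n^{-1/2}\, v(\zeta,y_n)^* \qquad (\zeta \in V_n),
$$
and $I$ is equivariant for the left regular representation. Letting $C(K_q)$ act by left multiplication, we obtain unital completely positive maps
$$
\theta: \OO \rightarrow \LH(\F), \quad \theta(f) = I^* f I, \qquad \theta': \OO' \rightarrow \LH(\F), \quad \theta'(f) = J^* f J.
$$

\begin{prop} \label{toeplitz}
Let $v$ be the representation of $K_q$ on $\F$.
\begin{enumerate}
\item[a)] For $f \in \OO$ and $f' \in \OO'$ we have
$$
(\id \otimes \theta)\Delta(f) = v(1 \otimes \theta(f))v^*, \qquad (\id \otimes \theta')\Delta^\cop(f') = v^*(1 \otimes \theta'(f'))v.
$$
\item[b)] Modulo compact operators, $II^*$ commutes with $\OO$ and $JJ^*$ commutes with $\OO'$. In particular $\theta$ and $\theta'$ are multiplicative modulo $\KH(\F)$.
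\item[c)] The images of $\theta$ and $\theta'$ commute modulo $\KH(\F)$.
\end{enumerate}
\end{prop}

\begin{proof}
a) The first formula holds because $I$ is equivariant. For $e_i \in V_m$ and $e_j \in V_n$ we have $\theta'(f')_{ij} = (c_m c_n)^{-1/2} \phi(v(e_i,y_m) f' v(e_j,y_n)^*)$. If $f'$ is polynomial, the identity $(\phi \otimes \id)\Delta = \phi(\,\cdot\,)1$ and \eqref{coeff} give
$$
\theta'(f')_{ij}\, 1 = \sum_{k,l} \theta'(f'_{(1)})_{kl}\, v_{ik} f'_{(2)} v_{jl}^*.
$$
This is the second formula.

b) For $\xi \in V_1$ define creation operators by $\ell_\xi \zeta = p_{\rho,n\rho}(\xi \otimes \zeta)$ and $r_\xi \zeta = p_{n\rho,\rho}(\zeta \otimes \xi)$, where $\zeta \in V_n$. From \eqref{coeff} we get
$$
a_\xi I \zeta = (c_{n + 1}/c_n)^{1/2} I \ell_\xi \zeta, \qquad b_\xi J \zeta = (c_{n + 1}/c_n)^{1/2} J r_\xi \zeta.
$$
Thus $(1 - II^*) a_\xi I = 0$, and by \eqref{clambda} we have $\theta(a_\xi) \equiv \ell_\xi$ and $\theta'(b_\xi) \equiv r_\xi$. Let $e_i$ run through an orthonormal basis of $V_1$. Unitarity gives $\sum_i a_{e_i} a_{e_i}^* = 1$, and $\sum_i \ell_{e_i} \ell_{e_i}^* = 1$ on $V_n$ for $n \geq 1$ because $V_n \subset V_1 \otimes V_{n - 1}$. Hence
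$$
\sum_i I^* a_{e_i} (1 - II^*) a_{e_i}^* I = 1 - \sum_i \theta(a_{e_i}) \theta(a_{e_i})^* \equiv 0.
$$
It follows that every $(1 - II^*) a_{e_i}^* I$ is compact. So $II^*$ commutes with the $a_\xi$ modulo compact operators, and Lemma \ref{generators} extends this to $\OO$. The argument for $J$ is identical, since $\sum_i b_{e_i} b_{e_i}^* = 1$ and $\sum_i r_{e_i} r_{e_i}^* \equiv 1$.

c) By b) and Lemma \ref{generators} it is enough to consider the commutators of $r_\eta$ with $\ell_\xi$ and $\ell_\xi^*$. The first one is zero. For $\zeta \in V_{n + 1} \subset V_1 \otimes V_n$ we have
$$
(r_\eta \ell_\xi^* - \ell_\xi^* r_\eta)\zeta = (\langle \xi| \otimes 1 \otimes 1)\bigl((1 \otimes p_{n\rho,\rho})(p_{\rho,n\rho} \otimes 1) - p_{\rho,n\rho,\rho}\bigr)(\zeta \otimes \eta).
$$
The second commutator preserves the finite dimensional spaces $V_n$, so it is compact by Lemma \ref{cartan}.
\end{proof}

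The Toeplitz operators attached to line bundles are essentially Cartan projections. For $\mu \in \weights^+$ let $g_\mu \in \KH(V(\mu))$ be the projection onto $\CC y_\mu$. Its image under the coaction of $\KH(V(\mu))$ is
$$
\delta(g_\mu) = \sum_{i,j} v(e_i,y_\mu) v(e_j,y_\mu)^* \otimes e_{ij} \in \OO' \otimes \KH(V(\mu)).
$$

\begin{lemma} \label{symbols}
For $\mu,\nu \in \weights^+$ we have
$$
(\id \otimes \theta)(f_{x_\nu}) \equiv \bigoplus_n p_{\nu,n\rho}, \qquad (\theta' \otimes \id)\delta(g_\mu) \equiv \bigoplus_n p_{n\rho,\mu}
$$
on $V(\nu) \otimes \F$ and on $\F \otimes V(\mu)$, respectively.
\end{lemma}

\begin{proof}
For $\zeta \in V_n$, formula \eqref{coeff} shows
\begin{align*}
v(x_\nu,e_j)\, v(x_n,\zeta) &= v(x_\nu \otimes x_n,\, p_{\nu,n\rho}(e_j \otimes \zeta)), \\
v(\zeta,y_n)\, v(e_j,y_\mu) &= v(p_{n\rho,\mu}(\zeta \otimes e_j),\, y_n \otimes y_\mu).
\end{align*}
Computing matrix elements with \eqref{schur}, we find that the two operators are exactly $\bigoplus_n (c_{\nu + n\rho}/c_{n\rho})\, p_{\nu,n\rho}$ and $\bigoplus_n (c_{n\rho + \mu}/c_{n\rho})\, p_{n\rho,\mu}$. The scalars tend to $1$.
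\end{proof}

\section{Duality for the quantum circle bundle} \label{secduality}

The goal of this section is to show that $\OO$ belongs to $\thick(\CC) \subset KK^{K_q}$. We first approximate $\OO$ by an object of this subcategory, and then use Toeplitz operators to invert the approximation.

\subsection{A finite approximation}

Let $\CC^W$ be the direct sum of $|W|$ copies of $\CC$. The classes $e^{\mu_w} \in R(T) = K_0^{K_q}(X)$ define a morphism $\kappa \in KK^{K_q}(\CC^W, X)$, which induces an isomorphism on $K_*^{K_q}$.

\begin{lemma} \label{torus}
The morphism $\kappa$ is invertible in $KK^T$.
\end{lemma}

\begin{proof}
Another $R(K)$-basis of $R(T)$ changes $\kappa$ by an automorphism of $\CC^W$. Taking tensor products, we may therefore assume that $K$ is simple. Yamashita \cite{Yamashita} proved that the evaluation maps of the continuous field $(C(K_s/T))_{s \in [q,1]}$ are $KK^T$-equivalences. The projections \eqref{linebundle} depend continuously on $s$, so $\kappa$ lifts to the field, and it suffices to treat $s = 1$. There $\kappa$ induces the map $R(T) \otimes_{R(K)} R(T) \rightarrow K^*_T(K/T)$, which is bijective by \cite{McLeod}. The Bruhat decomposition and Bott periodicity show that $C(K/T)$ lies in $\thick(\CC) \subset KK^T$, where $K^T_*$ detects isomorphisms.
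\end{proof}

Suppose that a torus acts on the unit disc through a character $\psi$, and write $\mathbb{T}_\psi$ for the boundary circle. Restriction to the boundary and equivariant Bott periodicity give an exact triangle
\begin{equation} \label{disc}
\CC \xrightarrow{\;1 - \psi\;} \CC \longrightarrow C(\mathbb{T}_\psi) \longrightarrow \Sigma\CC.
\end{equation}
For $\psi = e^\rho$ we have $\mathbb{T}_\psi = T/H$. Inducing to $K_q$, we see that $\OO$ is the cone of a morphism $t: X \rightarrow X$ which acts on $K_0^{K_q}(X) = R(T)$ as multiplication by $1 - e^\rho$. Morphisms out of $\CC^W$ correspond bijectively to $R(K)$-linear maps on $K_0^{K_q}$, so there is an endomorphism $\tilde{t}$ of $\CC^W$ with $\kappa \tilde{t} = t \kappa$. Let $\tilde{\OO} \in \thick(\CC)$ be its cone, and complete $(\kappa,\kappa)$ to a morphism of triangles by
$$
\omega \in KK^{K_q}(\tilde{\OO},\OO).
$$
By the five lemma, $\omega$ induces an isomorphism on $K_*^{K_q}$ and is invertible in $KK^T$.

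On $K_0^{K_q}$, the triangle defining $\tilde{\OO}$ yields the free resolution
$$
0 \longrightarrow R(T) \xrightarrow{\;1 - e^\rho\;} R(T) \longrightarrow R(H) \longrightarrow 0
$$
over $R(K)$. Applying $KK^{K_q}_*(-,\CC)$ to the triangle and using \eqref{perfect}, we obtain $KK_0^{K_q}(\tilde{\OO},\CC) = 0$ and
\begin{equation} \label{ext}
KK_1^{K_q}(\tilde{\OO},\CC) \cong \Ext^1_{R(K)}(R(H),R(K)) \cong R(T)/(1 - e^\rho) = R(H).
\end{equation}
As in the universal coefficient theorem, the first isomorphism sends an odd class to the extension of $K_0^{K_q}$-groups given by its exact triangle. To evaluate the second one on an extension $R(K) \rightarrow M \rightarrow R(H)$, choose an $R(K)$-linear lift $s: R(T) \rightarrow M$ of the restriction map and write $s((1 - e^\rho)a) = \chi(ba)$. The result is $b|_H$.

\subsection{The duality map}

Let $Y$ be a unital $K_q$-$C^*$-algebra and $V$ a finite dimensional representation. Write $\delta$ for the coaction on $Y_V = \KH(V \otimes Y)$. If $e \in Y_V$ is an $H$-invariant projection then $\delta(e) \in \OO' \otimes Y_V$, and we can form the positive contraction
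$$
\Theta(e) = (\theta' \otimes \id)\delta(e) \in \LH(\F) \otimes Y_V \subset \LH(\F \otimes V \otimes Y).
$$
The coaction on such operators sends $z \otimes y$ to $v_{12}(y_{(-1)} \otimes z \otimes y_{(0)})v_{12}^*$. Hence coassociativity and Proposition \ref{toeplitz} a) show that $\Theta(e)$ is $K_q$-invariant. Approximating $\delta(e)$ by algebraic tensors, we see from parts b) and c) that $\Theta(e)^2 - \Theta(e)$ and the commutators of $\Theta(e)$ with $\theta(\OO) \otimes 1$ lie in $\KH(\F) \otimes Y_V$. Moreover $fI \equiv I\theta(f)$ for $f \in \OO$. Therefore the module $L^2(K_q) \otimes V \otimes Y$, with $\OO$ acting on the first factor and with the operator
$$
2 (I \otimes 1) \Theta(e) (I^* \otimes 1) - 1,
$$
is an odd equivariant Kasparov $\OO$-$Y$-module. Denote its class by $\Psi_Y(e)$.

\begin{prop} \label{natural}
This construction extends to a natural transformation
$$
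\Psi_Y: K_0^H(Y) \rightarrow KK_1^{K_q}(\OO,Y)
$$
of functors on $KK^{K_q}$.
\end{prop}

\begin{proof}
Every character of $H$ occurs in some $V$, so for unital $Y$ the group $K_0^H(Y)$ is the Grothendieck group of equivalence classes of the projections considered above. The class $\Psi_Y(e)$ is additive for direct sums, is invariant under homotopies of $e$, and vanishes for $e = 0$. If $e \in Y_V$ and $e' \in Y_{V'}$ are $H$-equivariantly equivalent, then $e \oplus 0$ and $0 \oplus e'$ are homotopic through $H$-invariant projections. Hence $\Psi_Y$ is a well-defined homomorphism. It is natural for unital equivariant $*$-homomorphisms, and by adjoining units and using split exactness it extends to all algebras and all equivariant $*$-homomorphisms.

Now regard $Y \mapsto \Psi_Y$ as a functor into the additive category of homomorphisms of abelian groups. It is homotopy invariant, stable and split exact, because its source and target are. So it factors through $KK^{K_q}$, which is the asserted naturality.
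\end{proof}

\subsection{A character computation}

We now determine the duality map for $Y = \CC$ by counting multiplicities in Fock spaces.

\begin{prop} \label{index}
The map $\omega^* \Psi_\CC: R(H) \rightarrow KK_1^{K_q}(\tilde{\OO},\CC)$ is bijective.
\end{prop}

\begin{proof}
Fix $\mu \in \weights^+$. The projection $g_\mu$ represents $e^{w_0\mu}|_H$. Let $p = \bigoplus_n p_{n\rho,\mu}$ and let $\F_\mu \cong \bigoplus_n V(n\rho + \mu)$ be its range. By Lemma \ref{symbols} we may replace $\Theta(g_\mu)$ by $p$ in the definition of $\Psi_\CC(g_\mu)$. Hence $\Psi_\CC(g_\mu)$ is the class of the equivariantly semisplit extension
$$
0 \longrightarrow \KH(\F_\mu) \longrightarrow \T_\mu \xrightarrow{\;\pi\;} \OO \longrightarrow 0,
$$
where $\T_\mu = \{(z,f) \in \LH(\F_\mu) \oplus \OO \mid z \equiv p(\theta(f) \otimes 1)p\}$. Up to a sign which does not depend on $\mu$, the element $\omega^*\Psi_\CC(g_\mu)$ therefore corresponds under \eqref{ext} to the extension
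$$
0 \longrightarrow R(K) \longrightarrow K_0^{K_q}(\T_\mu) \xrightarrow{\;\pi_*\;} R(H) \longrightarrow 0.
$$

Let $\hat{R} = \prod_{\lambda \in \weights^+} \mathbb{Z}[V(\lambda)]$ be the $R(K)$-module of formal characters. For finite dimensional $V$, every irreducible representation has finite multiplicity in $V \otimes \F_\mu$. Sending an invariant projection on $V \otimes \T_\mu$ to its range in $V \otimes \F_\mu$ thus defines an $R(K)$-linear map $m: K_0^{K_q}(\T_\mu) \rightarrow \hat{R}$. On the submodule $R(K)$ it is the inclusion. Consequently $(m,\pi_*)$ identifies $K_0^{K_q}(\T_\mu)$ with a submodule $M$ of $\hat{R} \oplus R(H)$ which contains $R(K) \oplus 0$.

For $\nu \in \weights^+$, Lemmas \ref{symbols} and \ref{cartan} give
$$
(1 \otimes p)\bigl((\id \otimes \theta)(f_{x_\nu}) \otimes 1\bigr)(1 \otimes p) \equiv \bigoplus_n p_{\nu,n\rho,\mu}.
$$
So $(\bigoplus_n p_{\nu,n\rho,\mu}, f_{x_\nu})$ is an invariant projection on $V(\nu) \otimes \T_\mu$, and its class in $M$ is $(\sum_n [V(\nu + n\rho + \mu)], e^\nu|_H)$. Consider the map
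$$
s: R(T) \rightarrow \hat{R} \oplus R(H), \qquad s(a) = \Bigl(\sum_{n \geq 0} \chi(e^{\mu + n\rho} a),\; a|_H\Bigr).
$$
Each irreducible character occurs in only finitely many terms of the sum, so $s$ is well defined and $R(K)$-linear. We have just shown that $s(e^\nu) \in M$ for dominant $\nu$. Moreover, by telescoping,
$$
s((1 - e^\rho)a) = (\chi(e^\mu a),0) \in M.
$$
The dominant characters and the ideal $(1 - e^\rho)$ together span $R(T)$, so $s$ takes values in $M$. It is thus a lift as in the description of \eqref{ext}, and the last formula says that our extension corresponds to $e^\mu|_H$.

Since $w_0\rho = -\rho$, the element $w_0$ acts on $R(H)$, and the classes $e^{w_0\mu}|_H$ with $\mu \in \weights^+$ span $R(H)$. We conclude that \eqref{ext} identifies $\omega^*\Psi_\CC$ with the automorphism $\pm w_0$.
\end{proof}

\begin{theorem} \label{circle}
The morphism $\omega: \tilde{\OO} \rightarrow \OO$ is invertible in $KK^{K_q}$. For every closed subgroup $H' \subset T$ on which $e^\rho$ is trivial, $C(K_q/H')$ belongs to $\thick(\CC) \subset KK^{K_q}$.
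\end{theorem}

\begin{proof}
By Proposition \ref{natural}, $\omega^*\Psi_Y: K_0^H(Y) \rightarrow KK_1^{K_q}(\tilde{\OO},Y)$ is a natural transformation of homological functors. It is bijective for $Y = \CC$ by Proposition \ref{index}, and for $Y = \Sigma\CC$ because both groups vanish. By the five lemma it is bijective for $Y = \Sigma\tilde{\OO}$. In particular
$$
\omega^*: KK_0^{K_q}(\OO,\tilde{\OO}) \rightarrow KK_0^{K_q}(\tilde{\OO},\tilde{\OO})
$$
is onto, and we find $\omega'$ with $\omega'\omega = \id$. As $\omega$ is invertible in $KK^H$, the morphism $\omega\omega'$ restricts to the identity there. By \eqref{frobenius}, restriction to $H$ is injective on $KK^{K_q}(\OO,\OO)$. Hence $\omega\omega' = \id$.

The weight $\rho$ is primitive in $\weights$, so $H$ is a torus, and so is $H/H'$. Thus the $H$-algebra $C(H/H')$ is a tensor product of algebras $C(\mathbb{T}_\psi)$, and it lies in $\thick(\CC) \subset KK^H$ by \eqref{disc}. Inducing to $K_q$ gives $C(K_q/H') \in \thick(\OO) \subset \thick(\CC)$.
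\end{proof}

\section{The quantum flag manifold} \label{secflag}

In this section we apply Theorem \ref{circle} to the group $K \times K$ and translate the outcome into a statement about $G_q$.

\subsection{Two-sided actions}

The material of this subsection is part of the duality in \cite{Kitamura}. We give the arguments for the portion we use.

A \emph{two-sided algebra} is a $C^*$-algebra $B$ with a left coaction $\alpha$ and a right coaction $\beta$ of $C(K_q)$ which commute. Via $\tau$ this is the same as an action of $K_q \times K_q = (K \times K)_q$. We call $B$ \emph{framed} if it comes with a unital $*$-homomorphism $j: C(K_q) \rightarrow M(B)$ which is equivariant on both sides. In this case the fixed point algebra $B^\beta$ is a $G_q$-$C^*$-algebra, with coaction $\alpha$ and
$$
f \cdot a = j(f_{(1)})\, a\, j(S(f_{(2)})).
$$
Indeed, applying $\beta$ to the right hand side shows that it lies in $B^\beta$, and applying $\alpha$ gives the Yetter-Drinfeld condition. The structure theorem for Hopf modules, applied to the polynomial part of $\beta$, yields $B = [B^\beta j(C(K_q))] = [j(C(K_q)) B^\beta]$.

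Every $G_q$-$C^*$-algebra $A$ arises in this way. Namely, take $B = A \boxtimes C(K_q) \cong \hat{K}_q \ltimes_\red A$, with the left coaction of the braided tensor product and the right coaction given by translation on $C(K_q)$.

\begin{lemma} \label{corner}
Let $B$ be framed and let $p \in M(B)$ be a full projection which is invariant on both sides and commutes with $j(C(K_q))$. Then $p$ is a full $G_q$-invariant projection in $M(B^\beta)$.
\end{lemma}

\begin{proof}
Invariance is clear. We have $B = [BpB] = [B^\beta p B^\beta j(C(K_q))]$, and applying the conditional expectation $(\id \otimes \phi)\beta$ gives $B^\beta = [B^\beta p B^\beta]$.
\end{proof}

Equip $L^2(K_q)$ with the left and right regular coactions. For any two-sided algebra $B$, the algebra $\KH(L^2(K_q) \otimes B)$ is framed by $f \mapsto f \otimes 1$, and we define
$$
\Phi(B) = \KH(L^2(K_q) \otimes B)^\beta.
$$

\begin{prop} \label{functor}
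The construction $\Phi$ defines a triangulated functor $KK^{K_q \times K_q} \rightarrow KK^{G_q}$ with the following properties.
\begin{enumerate}
\item[a)] If $B$ is framed then $\Phi(B)$ is equivariantly Morita equivalent to $B^\beta$.
\item[b)] In $KK^{G_q}$ we have $\Phi(\CC) \cong E$, and $A \boxtimes E \cong \ind_{K_q}^{G_q} \res^{G_q}_{K_q}(A)$ for every $G_q$-$C^*$-algebra $A$.
\end{enumerate}
\end{prop}

\begin{proof}
On the level of algebras, $\Phi$ preserves homotopies, split extensions, suspensions and mapping cones. By Lemma \ref{corner} it preserves inclusions of invariant full corners, so it is stable. The universal property gives the triangulated functor.

a) Frame the linking algebra $\KH((L^2(K_q) \otimes B) \oplus B)$ by $f \mapsto (f \otimes 1) \oplus j(f)$, and apply Lemma \ref{corner} to the two diagonal projections.

b) Let $p \in E$ be the projection belonging to the trivial representation, that is, the characteristic function of the open subgroup $K_q$. Let $Q$ be either $A \boxtimes E$ or $\ind \res(A)$. In both cases there is a nondegenerate equivariant $*$-homomorphism $E \rightarrow M(Q)$, the image of $p$ is central, and $pQ \cong \res(A)$ as a $K_q$-algebra. In $\hat{K}_q \ltimes_\red E = \KH(L^2(K_q))$ the projection $p$ has rank one and satisfies $p\, j(f)\, p = \phi(f) p$. Hence $p$ is a full projection in the multiplier algebra of the framed algebra $B = \hat{K}_q \ltimes_\red Q$. It is invariant on both sides, and $pBp = pQ$ is $\res(A)$ with the trivial right coaction. By a) we get $Q \cong \Phi(B) \cong \Phi(\res(A))$ for both choices of $Q$. The case $A = \CC$ gives $E \cong \Phi(\CC)$.
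\end{proof}

\subsection{The flag manifold in the Kasparov category}

We can now prove the finiteness property announced in the introduction.

\begin{theorem} \label{flag}
The algebra $X = C(K_q/T)$ belongs to $\thick(E) \subset KK^{G_q}$. Moreover, $\kappa: \CC^W \rightarrow X$ is invertible in $KK^{K_q}$.
\end{theorem}

\begin{proof}
Let $B \subset C(K_q) \otimes C(K_q)$ be the subalgebra on which right translation by $T$ in the first factor agrees with left translation by $T$ in the second. It is a two-sided algebra for $\alpha = \Delta \otimes \id$ and $\beta = \id \otimes \Delta$, and it is framed by $j = \Delta$. We have $B^\beta = X \otimes 1$ and
$$
\Delta(f_{(1)})(a \otimes 1)\Delta(S(f_{(2)})) = f_{(1)} a S(f_{(2)}) \otimes 1.
$$
Hence $\Phi(B) \cong X$ in $KK^{G_q}$.

On the other hand, $\id \otimes \tau$ identifies $B$ with the $(K \times K)_q$-algebra $C((K \times K)_q/H')$, where $H' = \{(t,t^{-1}) \mid t \in T\}$. The sum of the fundamental weights of $K \times K$ is $(\rho,\rho)$, and the corresponding character is trivial on $H'$. Theorem \ref{circle} for the group $K \times K$ therefore shows that $B \in \thick(\CC)$. Applying $\Phi$ we obtain $X \in \thick(E)$.

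As a $K_q$-algebra, $E$ is Morita equivalent to a direct sum of copies of $\CC$. So $X$, and with it the cone of $\kappa$, lies in the localising subcategory of $KK^{K_q}$ generated by $\CC$. This cone has vanishing $K_*^{K_q}$, and hence it is zero.
\end{proof}

\section{The assembly map with coefficients} \label{secassembly}

In this last section we construct the dual Dirac morphism and draw the consequences for $G_q$ and for $\hat{K}_q$.

\subsection{The dual Dirac morphism}

Right translation by $T$ commutes with the action of $G_q$ on $C(K_q)$. Its spectral subspaces are therefore $G_q$-equivariant Hilbert $X$-modules. As $K_q$-equivariant modules they are the finitely generated projective modules defined by \eqref{linebundle}, the isomorphism being induced by $\eta \otimes a \mapsto v(\xi,\eta)a$. Using the spectral subspaces of weights $\mu_w$ we lift $\kappa$ to an element of $KK^{G_q}(\CC^W,X)$, again denoted by $\kappa$. Its component at $w = 1$ is the unit map $\iota: \CC \rightarrow X$.

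\begin{theorem} \label{dualdirac}
The morphism $\kappa \circ \Dirac^W: \PP^W \rightarrow X$ is invertible in $KK^{G_q}$. If $\partial: X \rightarrow \PP$ is the component of its inverse at $w = 1$, then $\partial\iota$ is a dual Dirac morphism. The idempotent $\gamma = \Dirac\partial\iota \in KK^{G_q}(\CC,\CC)$ satisfies $\iota\gamma = \iota$.
\end{theorem}

\begin{proof}
By Theorem \ref{flag}, $\kappa \circ \Dirac^W$ is a morphism between objects of $\CI$ which is invertible in $KK^{K_q}$. Hence it is invertible, and $\partial\iota\Dirac = \id$ by the definition of $\partial$.

In particular $\PP$ is a retract of $X$, so both lie in $\thick(E)$. Proposition \ref{functor} b) now shows that
\begin{equation} \label{cellular}
A \boxtimes \PP \in \CI \quad \text{and} \quad A \boxtimes X \in \CI
\end{equation}
for every $A$. The morphism $\id_A \boxtimes \Dirac$ is invertible in $KK^{K_q}$, since $A \boxtimes -$ is a functor on that category. For $A = X$ its source and target lie in $\CI$, so it is invertible in $KK^{G_q}$, and $\id_X \boxtimes \gamma = \id_X$. Therefore $\iota\gamma = (\id_X \boxtimes \gamma)\iota = \iota$.
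\end{proof}

For a $G_q$-$C^*$-algebra $A$ let $\gamma_A$ be the endomorphism of $K_*(G_q \ltimes_\red A)$ induced by $\id_A \boxtimes \gamma$, and let
$$
\iota_A: K_*(G_q \ltimes_\red A) \rightarrow K_*(G_q \ltimes_\red (A \boxtimes C(K_q/T)))
$$
be induced by $\id_A \boxtimes \iota$. We arrive at our main result.

\begin{theorem} \label{main}
Let $G$ be a simply connected complex semisimple Lie group, let $q \in (0,1)$, and let $A$ be any separable $G_q$-$C^*$-algebra.
\begin{enumerate}
\item[a)] The assembly map $\mu_A: K_*^\top(G_q;A) \rightarrow K_*(G_q \ltimes_\red A)$ has a left inverse which is natural in $A$. Its image is the image of $\gamma_A$.
\item[b)] We have $K_*(G_q \ltimes_\red A) = \im(\mu_A) \oplus \ker(\iota_A)$. In particular, $\mu_A$ is bijective if and only if $\iota_A$ is injective.
\item[c)] The assembly map with coefficients in $A \boxtimes C(K_q/T)$ is bijective, and there is a natural isomorphism
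$$
K_*^\top(G_q;A)^{\oplus |W|} \cong K_*(G_q \ltimes_\red (A \boxtimes C(K_q/T))).
$$
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{cellular} and the remark following it, we may take $\id_A \boxtimes \Dirac: A \boxtimes \PP \rightarrow A$ for the morphism $\tilde{A} \rightarrow A$ defining $\mu_A$. Let $\partial_A$ be the map induced by $\id_A \boxtimes \partial$. Applying the functor $K_*(G_q \ltimes_\red (A \boxtimes -))$ to Theorem \ref{dualdirac} gives
$$
\partial_A \iota_A \mu_A = \id, \qquad \mu_A \partial_A \iota_A = \gamma_A, \qquad \iota_A \gamma_A = \iota_A.
$$
The first two relations prove a). The last two show that $\ker(\iota_A) = \ker(\gamma_A)$, which proves b). Part c) follows from \eqref{cellular} and the isomorphism $\PP^W \cong X$.
\end{proof}

Theorem \ref{dualdirac} also yields equivariant Poincar\'e duality in the sense of \cite{NV}.

\begin{theorem} \label{poincare}
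For all $G_q$-$C^*$-algebras $A$ and $B$ there is a natural isomorphism
$$
KK^{G_q}_*(C(K_q/T) \boxtimes A, B) \cong KK^{G_q}_*(A, C(K_q/T) \boxtimes B).
$$
\end{theorem}

\begin{proof}
The idempotents $\gamma \boxtimes \id_A$ have images $\PP \boxtimes A$, and they satisfy $z \circ (\gamma \boxtimes \id_A) = (\gamma \boxtimes \id_B) \circ z$ for all $z \in KK^{G_q}_*(A,B)$. So $KK^{G_q}_*(\PP \boxtimes A,B)$ and $KK^{G_q}_*(A,\PP \boxtimes B)$ are the same direct summand of $KK^{G_q}_*(A,B)$. Now use $X \cong \PP^W$.
\end{proof}

\subsection{The discrete dual}

The quantum subgroup $\hat{K}_q \subset G_q$ corresponds to the solvable factor in the Iwasawa decomposition of $G$. Its assembly map is defined as in section \ref{seckk}, with the trivial subgroup in place of $K_q$, see \cite{Meyer}, \cite{Vfree}. Thus it is induced by a morphism $\tilde{A} \rightarrow A$ in $KK^{\hat{K}_q}$ whose cone is $KK$-contractible as a $C^*$-algebra.

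\begin{theorem} \label{discrete}
Let $K$ be a simply connected compact semisimple Lie group and let $q \in (0,1)$. For every separable $\hat{K}_q$-$C^*$-algebra $A$ the morphism $\hat{K}_q \ltimes_\red \tilde{A} \rightarrow \hat{K}_q \ltimes_\red A$ is a $KK$-equivalence. In particular, $\hat{K}_q$ satisfies the Baum-Connes conjecture with arbitrary coefficients.
\end{theorem}

\begin{proof}
We must show that $\hat{K}_q \ltimes_\red N$ is $KK$-contractible whenever the $\hat{K}_q$-algebra $N$ is $KK$-contractible as a $C^*$-algebra. Give $B = \hat{K}_q \ltimes_\red N$ the dual right coaction and the trivial left coaction. The canonical map $C(K_q) \rightarrow M(B)$ is equivariant on the right. So the proof of Proposition \ref{functor} a), with the left coactions omitted, shows that $N' = \Phi(B)$ is $\hat{K}_q$-equivariantly Morita equivalent to $B^\beta = N$.

As $N'$ is a $G_q$-algebra, we have the triangulated functor $N' \boxtimes -: KK^{K_q} \rightarrow KK$. It vanishes on $\CC$. By Theorem \ref{circle}, applied to the trivial subgroup, it then vanishes on $C(K_q)$. This proves the claim, since $N' \boxtimes C(K_q) \cong \hat{K}_q \ltimes_\red N'$ is Morita equivalent to $\hat{K}_q \ltimes_\red N$.
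\end{proof}

\subsection{Trivial coefficients and rank one}

We first explain how Theorem \ref{main} b) gives back the bijectivity of $\mu_\CC$. By the Plancherel theorem, as used in \cite{MV}, the principal series representations identify $C^*_\red(G_q)$ with $\bigoplus_{\mu \in \weights^+} C(T,\KH(\mathcal{H}_\mu))^{W_\mu}$, where $W_\mu$ is the stabiliser of $\mu$. The minimal $K_q$-type makes each summand Morita equivalent to $C(T/W_\mu)$.

Left multiplication by $X$ extends the principal series to covariant representations. The full and reduced crossed products of $X$ agree, by the imprimitivity theorem \cite{Vaes} for the amenable Borel subgroup $T \bowtie \hat{K}_q$. Hence the direct sum of the pullback maps $K^*(T/W_\mu) \rightarrow K^*(T)$ factors through $\iota_\CC$. Let $T_\mu$ be the subtorus generated by the coroots orthogonal to $\mu$. Then $T/W_\mu \rightarrow T/T_\mu$ is a fibre bundle whose fibre is a product of alcoves, and so it is a homotopy equivalence. Since $T \rightarrow T/T_\mu$ has a section, the pullback maps are injective, and so is $\iota_\CC$.

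We end with the case of rank one, where our results combine with the complementary series homotopy of \cite{Vfree}.

\begin{theorem} \label{rankone}
If $G$ is a product of copies of $SL(2,\CC)$ then $\gamma = 1$, and $\mu_A$ is bijective for every separable $G_q$-$C^*$-algebra $A$.
\end{theorem}

\begin{proof}
For $G = SL(2,\CC)$ it is shown in \cite{Vfree} that $\CC$ is a retract of $X$ in $KK^{G_q}$. Taking exterior tensor products, the same holds for products of such groups. By Theorem \ref{flag} we get $\CC \in \CI$. Hence $\Dirac$ is invertible and $\gamma = 1$, and Theorem \ref{main} a) applies.
\end{proof}

\end{document}
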